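\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\KL}{KL}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The double cap conjecture in high dimension]{Quantitative stability in the projective isodiametric inequality and the double cap conjecture in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

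\begin{abstract}
We prove Kalai's double cap conjecture in every sufficiently large dimension: a measurable subset of $S^{n-1}$ without two orthogonal vectors has at most the measure of two opposite caps of radius $\pi/4$. The inequality comes with a stability estimate, with sharp exponent and a constant independent of $n$. It follows that balls are the only isodiametric sets in real projective spaces of large dimension, and that the measurable chromatic number of $\R^n$ is at least of order $\sqrt n\,2^{n/2}$.
\end{abstract}

\maketitle

\section{Introduction}
Among all sets of given diameter, balls have the largest volume. This {\it isodiametric inequality} holds in $\R^n$ \cite{Bi}, on spheres and in hyperbolic spaces \cite{Sch,BS1}. It is also stable. Maggi, Ponsiglione and Pratelli \cite{MPP} showed that the $L^1$-distance of a subset of $\R^n$ from the family of balls is at most a dimensional constant times the square root of its isodiametric deficit; see \cite{BS2} for the other two geometries. The proofs use convex envelopes or symmetrization. Neither tool is available for large sets in the real projective space $\RP^{n-1}$, where the isodiametric problem contains a well-known open question.

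Let $\sigma$ denote the uniform probability measure on a sphere. Call $A\subset S^{n-1}$ {\it orthogonal-free} if $x\cdot y\ne0$ for all $x,y\in A$. A compact set is orthogonal-free exactly when its image in $\RP^{n-1}$ has diameter less than $\pi/2$. For a unit vector $e$ we set
\[
D(e,\alpha)=\{x\in S^{n-1}:|x\cdot e|>\cos\alpha\},\qquad D(e)=D(e,\pi/4).
\]
The {\it double cap} $D(e)$ is orthogonal-free, and its measure is
\[
d_n=\sigma(D(e))=(1+o(1))\sqrt{\frac{8}{\pi n}}\;2^{-n/2}.
\]
Witsenhausen \cite{Wi} asked in 1974 how large a measurable orthogonal-free set can be, and proved the bound $1/n$. Frankl and Wilson \cite{FW} obtained an exponential bound, which Raigorodskii \cite{Ra} improved to about $1.225^{-n}$. For bounds in low dimensions see \cite{DP,BKOV}. Kalai's {\it double cap conjecture} \cite{Ka} states that the answer is $d_n$. To our knowledge it has not been proved for any $n\ge3$, and the exponential rate $2^{-n/2}$ has been open as well. The aim of this paper is to prove the conjecture for all large $n$, in a quantitative form based on the {\it deficit}
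\[
\delta(A)=1-\frac{\sigma(A)}{d_n}.
\]

\subsection*{The main results}
Our first result has the same form as the Euclidean estimate \cite[Theorem 1]{MPP}.

\begin{theorem}\label{thm:main}
There are absolute constants $n_0$ and $C$ with the following property. If $n\ge n_0$ and $A\subset S^{n-1}$ is measurable and orthogonal-free, then $\sigma(A)\le d_n$, and there exists a unit vector $e$ such that
\begin{equation}\label{main}
\frac{\sigma(A\,\triangle\,D(e))}{d_n}\le C\,\delta(A)^{1/2}.
\end{equation}
In particular, $\sigma(A)=d_n$ only if $A$ is a double cap up to a null set.
\end{theorem}

This solves the projective isodiametric problem for every diameter.

\begin{theorem}\label{thm:proj}
Let $n\ge n_0$. A measurable subset of $\RP^{n-1}$ of diameter $\ell<\pi/2$ has at most the volume of a ball of radius $\ell/2$. Equality holds only if it is such a ball up to a null set.
\end{theorem}

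The next consequence was one of Kalai's motivations for the conjecture. It should be compared with the density bound $(1.268+o(1))^{-n}$ of Bachoc, Passuello and Thiery \cite{BPT}.

\begin{corollary}\label{cor:chrom}
Let $n\ge n_0$. A measurable subset of $\R^n$ without two points at distance $1$ has upper density at most $d_n$. Hence the measurable chromatic number of $\R^n$ is at least $(1+o(1))\sqrt{\pi n/8}\;2^{n/2}$.
\end{corollary}

\begin{remark}[Constants]
We do not compute $n_0$, and the conjecture remains open in low dimensions, in particular for $n=3$. The exponent $1/2$ in \eqref{main} is optimal, as we show in Section~\ref{sec:examples}.
\end{remark}

\subsection*{Strategy of the proof}
An orthogonal-free set may have inner products of both signs, and may look like dust at every scale. We show in three stages that a nearly optimal one behaves like a pair of opposite sets with positive inner products.

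In Section~\ref{sec:gap} we turn one forbidden inner product into a forbidden interval. For compact sets, the distribution of $x\cdot y$ has a density with about $n/2$ controlled derivatives, and this density vanishes near the forbidden value. By Taylor's formula it is then extremely small on a whole interval. The smoothing effect of spherical means was used in this problem by DeCorte and Pikhurko \cite{DP}, and Lemma~\ref{lem:sep} below is in the spirit of the forbidden intersection theorem of Frankl and R\"odl \cite{FR}.

In Section~\ref{sec:local} we prove that almost all of a large orthogonal-free set lies near a double cap. We represent two random points of the set by Gaussian vectors, and move the correlation of these vectors from $0$ towards $-1$. The law of the inner product depends analytically on the correlation, so it cannot jump over the forbidden interval. Talagrand's transport inequality \cite{Ta} then gives the sharp exponent.

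In Section~\ref{sec:proof} we pass to the exact result. In suitable coordinates, the Blaschke--Santal\'o inequality bounds the integral of $e^{s}$ over a centered set with positive inner products, while we need to bound the integral of about $e^{s/2}$. The room between these two weights absorbs the errors and gives \eqref{main}.

\subsection*{Connection between the isodiametric problem and orthogonal-free sets}
Let $v(b)$ be the measure of a cap of radius $b$. The isoperimetric inequality of L\'evy and Schmidt (see \cite[Section 2.1]{Led}) says that the open $\rho$-neighborhood of a nonempty set of measure $v(b)$ has measure at least $v(\min\{b+\rho,\pi\})$. It reduces Theorem~\ref{thm:proj} to Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
Lift the set to $A=-A\subset S^{n-1}$, and write $\sigma(A)=2v(b)$. Let $U$ be the open $\rho$-neighborhood of $A$, where $\rho=\pi/4-\ell/2$. Then $U$ is orthogonal-free. By continuity $x\cdot y>0$ for all $x,y$ in one connected component of $U$, so no component is its own opposite. Choose one component from each opposite pair, and let $U^+$ be their union. It contains the $\rho$-neighborhood of $A\cap U^+$, a set of measure $v(b)$. Therefore
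\[
2v(b+\rho)\le2\sigma(U^+)=\sigma(U)\le 2v(\pi/4),
\]
that is, $b\le\ell/2$. If equality holds, then the open set $U$ is a double cap $D(e)$ up to a null set. So $U\subset\overline{D(e)}$ and $A\subset\overline{D(e,\ell/2)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chrom}]
If $X\subset\R^n$ avoids the distance $1$, then $\{x\in S^{n-1}:z+x/\sqrt2\in X\}$ is orthogonal-free for every $z$. Apply Theorem~\ref{thm:main} and average over $z$ in a large cube.
\end{proof}

\section{Sets avoiding one distance}\label{sec:gap}

Throughout the paper $c$ and $C$ denote positive absolute constants, which may change from line to line, unless a dependence is stated. In this section we work on $S^m$, with $m$ sufficiently large. We write $B(x,r)$ for open geodesic balls. If $\zeta$ is uniform on the unit sphere of $\R^m$ and $z\in\R^m$, then
\begin{equation}\label{conc}
\Prob\big(|\zeta\cdot z|>\eta|z|\big)\le 2e^{-m\eta^2/2}.
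\end{equation}

\begin{lemma}\label{lem:gap}
Let $E,F\subset S^m$ be compact, and suppose that $x\cdot y\neq t$ for all $x\in E$, $y\in F$. Let $f,g\ge0$ be $L^2$ functions vanishing outside $E$ and $F$ respectively. Then, for $0<\eta\le1$,
\[
\iint_{|x\cdot y-t|\le\eta}f(x)g(y)\,d\sigma(x)\,d\sigma(y)\le 3^m\,\eta^{m/2-2}\,\|f\|_2\|g\|_2 .
\]
\end{lemma}

\begin{proof}
Assume $\|f\|_2=\|g\|_2=1$, and set $\lambda=(m-1)/2$. The operator with kernel $e^{i\xi\,x\cdot y}$, $\xi>0$, acts on spherical harmonics of degree $k$ as multiplication by $i^k\,\Gamma(\lambda+1)(2/\xi)^\lambda J_{k+\lambda}(\xi)$, see \cite[Chapter IV]{SW}. Here the Bessel function satisfies $|J_{k+\lambda}|\le1$, and $\Gamma(\lambda+1)\le\lambda^\lambda$. Hence the image $p$ of the measure $f\sigma\otimes g\sigma$ under $(x,y)\mapsto x\cdot y$ satisfies
\[
|\widehat p(\xi)|\le\min\{1,(m/|\xi|)^\lambda\},\qquad \xi\in\R.
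\]
Let $j=\lfloor\lambda\rfloor-2$. By Fourier inversion, $p$ is a function of class $C^j$ on $\R$ with
\[
\|p^{(j)}\|_\infty\le\frac1{2\pi}\int_\R|\xi|^j|\widehat p(\xi)|\,d\xi\le m^{j+1}.
\]
By compactness $p$ vanishes in a neighborhood of $t$. Taylor's formula gives $p\le m^{j+1}\eta^j/j!$ on $[t-\eta,t+\eta]$. The integral in the statement is therefore at most $2m(em/j)^j\eta^{j+1}$. Finally $j+1\ge m/2-2$, and $2m(em/j)^j\le3^m$ for large $m$.
\end{proof}

Let $M_rf(u)$ be the average of $f$ over the points at distance $r$ from $u$. This is a symmetric Markov operator. For $0<r\le\pi/2$ and $a=\sin^2r$ we put $Q_a=M_r^2$. If $u_1$ has law $Q_a(u,\cdot)$, then the spherical law of cosines gives
\begin{equation}\label{Qlaw}
1-u\cdot u_1=a(1+\xi),
\end{equation}
where $\xi$ is distributed as a coordinate of a uniform point of $S^{m-1}$. A coordinate on $S^k$ has density $c_k(1-t^2)^{(k-2)/2}$, with $c_k$ increasing in $k$ and $c_k\le\sqrt k$. Since $1-(u\cdot u_1)^2\ge a(1-\xi^2)$, it follows that
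\begin{equation}\label{Qdens}
\frac{dQ_a(u,\cdot)}{d\sigma}(u_1)\le a^{-m/2}(1-\xi^2)^{-1/2}.
\end{equation}

The next lemma says that, after removing a tiny part, two sets which avoid a small distance also avoid all appreciably smaller distances.

\begin{lemma}\label{lem:sep}
There is an absolute constant $c_0\in(0,1)$ such that every compact $E\subset S^m$ has a subset $E^\flat$, with $\sigma(E\setminus E^\flat)\le e^{-c_0m}$ and $(-E)^\flat=-E^\flat$, for which the following holds. If $e^{-m}\le T\le c_0$ and $u\cdot v\ne1-T$ on $E\times F$, then
\[
u\cdot v<1-\tfrac34T\qquad\text{on }E^\flat\times F^\flat.
\]
\end{lemma}

\begin{proof}
Let $\eta<1/2$ be a small absolute constant, fixed below. Put $\theta=e^{-m\eta^2/8}$ and $c_0=\eta^2/10$. Let $\mathcal A$ be the set of powers of $1+\eta$ lying in $[e^{-m}/16,1]$, and define
\[
E^\flat=\{u\in E:\ Q_a\one_E(u)\ge\theta\ \text{ for all }a\in\mathcal A\}.
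\]
If $Z=\{u\in E:Q_a\one_E(u)<\theta\}$, then $\sigma(Z)^2\le\|M_r\one_Z\|_2^2=\langle\one_Z,Q_a\one_Z\rangle\le\theta\sigma(Z)$. Since $\mathcal A$ has $O(m/\eta)$ elements, $\sigma(E\setminus E^\flat)\le e^{-c_0m}$.

Suppose that $u\in E^\flat$, $v\in F^\flat$ and $T_0:=1-u\cdot v\le 3T/4$. Choose $a\in\mathcal A$ with $a\le(T-T_0)/2\le(1+\eta)a$; then $T/16\le a\le T/2$. Let $u_1,v_1$ be independent, with laws $Q_a(u,\cdot)$ and $Q_a(v,\cdot)$. By \eqref{Qlaw},
\[
u_1=(1-y)u+\sqrt{y(2-y)}\,\zeta,\qquad v_1=(1-y')v+\sqrt{y'(2-y')}\,\zeta',
\]
where $y=a(1+\xi)$, $y'=a(1+\xi')$, and $\zeta,\zeta'$ are independent uniform unit vectors in $u^\perp$ and $v^\perp$. By \eqref{conc}, outside an event of probability $10e^{-m\eta^2/2}$ we have
\[
|\xi|,\ |\xi'|,\ |\zeta\cdot\zeta'|\le\eta,\qquad |\zeta\cdot v|,\ |\zeta'\cdot u|\le\eta\sqrt{2T_0}.
\]
When these bounds hold, using $T\le\eta$,
\[
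1-u_1\cdot v_1=T_0+2a+O(\eta T)=T+O(\eta T),
\]
with implied constants independent of $\eta$. So with probability at least $\theta^2-10e^{-m\eta^2/2}$ we have $u_1\in E$, $v_1\in F$, $|\xi|,|\xi'|\le\eta$ and $|u_1\cdot v_1-(1-T)|\le C\eta T$.

Let $f$ be the density of $u_1$, restricted to $E\cap\{|\xi|\le\eta\}$, and define $g$ in the same way from $v_1$. By \eqref{Qdens}, $\|f\|_2^2$ and $\|g\|_2^2$ are at most $2(16/T)^{m/2}$. Lemma~\ref{lem:gap} and $T\ge e^{-m}$ give
\[
\theta^2-10e^{-m\eta^2/2}\le 3^m(C\eta T)^{m/2-2}\cdot2(16/T)^{m/2}\le 2(C\eta)^{-2}\big(12e^2\sqrt{C\eta}\big)^m .
\]
If $\eta$ is small enough, the right side is at most $e^{-m}$, a contradiction for large $m$.
\end{proof}

For the exact result we also need an estimate without any additive error.

\begin{lemma}\label{lem:nbhd}
For every $c_1>0$ there is $c_2>0$ such that the following holds for large $m$. Let $1/m\le r\le\pi/2$, and let $Z,Y\subset S^m$ be compact sets with no pair of points $x\in Z$, $y\in Y$ at distance $r$. If $R=S^m\setminus Y$ has $\sigma(R)\le e^{-c_1m}$, then
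\[
\sigma(Z)\le\Big(2^{-m}+C\,e^{-c_2mr}\cos^m(0.9\,r)\Big)\,\sigma(R).
\]
\end{lemma}

\begin{proof}
We may assume $\sigma(Z)>0$. Put $\theta=300^{-m}$, and split $Z$ into
\[
Z_0=\{x\in Z:\sigma(Z\cap B(x,r/10))\ge\theta r^m\},\qquad Z_1=Z\setminus Z_0.
\]

\step{Case I: $\sigma(Z_1)\ge\sigma(Z)/2$.}
By comparing volumes, the part of $Z_1$ in a closed ball of radius $2r$ is covered by at most $41^m$ balls of radius $r/10$ centered in $Z_1$. Thus it has measure at most $41^m\theta r^m$. Let $a=\sin^2r\ge(2r/\pi)^2$. In \eqref{Qlaw} we have $\Prob(1-\xi^2<1/16)\le3^{-m}$ for large $m$. So \eqref{Qdens} gives, at every point,
\[
Q_a\one_{Z_1}\le4\Big(\frac{\pi}{2r}\Big)^m41^m\theta r^m+3^{-m}\le2\cdot3^{-m}.
\]
The function $M_r\one_{Z_1}$ vanishes on $Y$. By the Cauchy--Schwarz inequality,
\[
\sigma(Z_1)^2\le\sigma(R)\,\|M_r\one_{Z_1}\|_2^2\le 2\cdot3^{-m}\sigma(R)\,\sigma(Z_1),
\]
and hence $\sigma(Z)\le2^{-m}\sigma(R)$.

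\step{Case II: $\sigma(Z_0)\ge\sigma(Z)/2$.}
Let $U$ be the open $0.9\,r$-neighborhood of $Z_0$. We claim that
\begin{equation}\label{RU}
\sigma(R)\ge c\,\sigma(U).
\end{equation}
Let $\eta$ be a small absolute constant with $1/\eta$ an integer. For $z\in U$ we have $\sigma(Z\cap B(z,r))\ge\theta r^m$. Divide $[0,r)$ into intervals of length $\eta r$. There are one such interval $[\rho,\rho+\eta r)$ and a set $U'\subset U$ with $\sigma(U')\ge\eta\,\sigma(U)$ such that
\[
Z^z=\{x\in Z:\rho\le\operatorname{dist}(x,z)<\rho+\eta r\}
\]
has measure at least $\eta\theta r^m$ for every $z\in U'$. Define $\psi\in[0,r]$ by $\cos\rho\cos\psi=\cos r$. Let $y=z\cos\psi+\zeta\sin\psi$, with $\zeta$ a uniform unit vector in $z^\perp$. By \eqref{conc}, each $x\in Z^z$ satisfies $|x\cdot y-\cos r|\le2\eta r^2$ with probability at least $3/4$. By Markov's inequality, with probability at least $1/2$ the point $y$ belongs to
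\[
Y^*=\Big\{y:\ \sigma\{x\in Z:|x\cdot y-\cos r|\le2\eta r^2\}\ge\tfrac12\eta\theta r^m\Big\}.
\]
That is, $M_\psi\one_{Y^*}\ge1/2$ on $U'$, and so $\sigma(Y^*)\ge\eta\,\sigma(U)/2$. On the other hand, Lemma~\ref{lem:gap} gives
\[
\tfrac12\eta\theta r^m\,\sigma(Y^*\cap Y)\le3^m(2\eta r^2)^{m/2-2}\,\sigma(Z)^{1/2}\sigma(Y^*\cap Y)^{1/2}.
\]
If $900\sqrt{2\eta}<1/4$, then, since $r\ge1/m$, this yields $\sigma(Y^*\cap Y)\le4^{-m}\sigma(Z)\le2\cdot4^{-m}\sigma(U)$ for large $m$. This proves \eqref{RU}.

Write $\sigma(Z_0)=v(b)$ and $b'=b+0.9\,r$. By \eqref{RU} and the isoperimetric inequality, $v(b')\le C\sigma(R)\le Ce^{-c_1m}$. Hence $b'<\pi/2$ and $\cot b'\ge c_3$, where $c_3>0$ depends only on $c_1$. On $(0,\pi/2]$ the function $v(b)$ is proportional to $\int_0^{\sin b}t^{m-1}(1-t^2)^{-1/2}\,dt$, so $v(b)/\sin^mb$ is increasing. Therefore
\[
\frac{v(b)}{v(b')}\le\Big(\frac{\sin b}{\sin b'}\Big)^m=\cos^m(0.9\,r)\big(1-\cot b'\,\tan(0.9\,r)\big)^m\le\cos^m(0.9\,r)\,e^{-0.9\,c_3mr}.
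\]
Since $\sigma(Z)\le2v(b)$, the lemma follows.
\end{proof}

\section{Localization near a double cap}\label{sec:local}

This section is devoted to the following statement, which already determines the exponential rate in Witsenhausen's problem.

\begin{proposition}\label{prop:local}
For every $\eps\in(0,\pi/4)$ there is $c(\eps)>0$ such that, for large $n$, every compact orthogonal-free set $A\subset S^{n-1}$ has a unit vector $e$ with
\[
\sigma\big(A\setminus D(e,\pi/4+\eps)\big)\le e^{-c(\eps)n}\,d_n.
\]
\end{proposition}

We argue with sequences of dimensions $n\to\infty$. A sequence of compact sets $E_n\subset S^{n-1}$ is {\it large} if $\sigma(E_n)\ge2^{-n/2}e^{-o(n)}$. Let $\mu_n$ be the normalized restriction of $\sigma$ to $E_n$. We say that $E_n$ is {\it concentrated at} $z_n\in\R^n$, $|z_n|\le1$, if for every $\rho>0$ there is $\beta>0$ such that, for large $n$,
\begin{equation}\label{pure}
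\sup_{|v|=1}\mu_n\{x:(x-z_n)\cdot v>\rho\}\le e^{-\beta n}.
\end{equation}
In this case the barycenter of $\mu_n$ is $z_n+o(1)$.

\begin{lemma}\label{lem:extract}
Let $A_n$ be large. Along a subsequence, there are large sets $E_n\subset A_n$ concentrated at $qe_n$, where $|e_n|=1$ and $0\le q\le1/\sqrt2$.
\end{lemma}

\begin{proof}
For $p\ge0$ let
\[
\Phi(p)=\limsup_{n\to\infty}\frac1n\log\Big(2^{n/2}\sup_{|v|=1}\sigma\big(A_n\cap\{x\cdot v\ge p\}\big)\Big).
\]
This function is nonincreasing, $\Phi(0)\ge0$, and $\Phi(p)<0$ for $p>1/\sqrt2$. Let $q=\sup\{p:\Phi(p)\ge0\}$. By a diagonal argument, along a subsequence there are unit vectors $e_n$ and numbers $p_n\to q$ such that $E_n=A_n\cap\{x\cdot e_n\ge p_n\}$ is large.

Let $x\in E_n$ and $(x-qe_n)\cdot v>\rho$, with $|v|=1$ and $n$ large. Then either $x\cdot e_n>q+\rho/2$, or $x\cdot v'>\rho/2$, where $v'$ is the normalized projection of $v$ on $e_n^\perp$. In the second case the inner product of $x$ with the unit vector in the direction of $qe_n+(\rho/2)v'$ is at least $\sqrt{q^2+\rho^2/4}-o(1)$. So these points $x$ lie in two caps $\{x\cdot v''\ge p\}$, where $p>q$ depends only on $q$ and $\rho$. Since $\Phi(p)<0$, we obtain \eqref{pure}.
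\end{proof}

We write $\KL$ for the relative entropy and $\gamma_n$ for the standard Gaussian measure on $\R^n$.

\begin{theorem*}[\cite{Ta}]
Every random vector $Y$ in $\R^n$ has a coupling with $G\sim\gamma_n$ such that $\E|Y-G|^2\le2\KL(\operatorname{law}(Y)\,\|\,\gamma_n)$.
\end{theorem*}

It follows that every probability measure $\nu$ on $S^{n-1}$ with $K=\KL(\nu\|\sigma)<\infty$ has a coupling $(X,G)$ with $\gamma_n$ such that
\begin{equation}\label{tal}
\frac{\E\,X\cdot G}{\sqrt n}\ge e^{-K/n}-\sqrt{\frac2n}.
\end{equation}
Indeed, let $\varrho$ be independent of $X\sim\nu$ and distributed as $|G|$, and put $Y=\lambda\varrho X$ with $\lambda=e^{K/n}$. The relative entropy of $Y$ is $K+\frac n2(\lambda^2-1)-n\log\lambda=\frac n2(\lambda^2-1)$. Talagrand's inequality then reads $\E\,\varrho X\cdot G\ge n/\lambda$, and \eqref{tal} follows from $\E(\varrho-\sqrt n)^2\le2$.

The next lemma improves on \eqref{tal} by first observing $X$ through Gaussian noise, as in Eldan's stochastic localization \cite{El}.

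\begin{lemma}\label{lem:width}
Let $E_n$ be large and concentrated at $z_n$, with $|z_n|=q\le1/\sqrt2$. There are couplings $(X,G)$ of $\mu_n$ and $\gamma_n$ such that
\[
\omega:=\liminf_{n\to\infty}\frac{\E\,X\cdot G}{\sqrt n}\ge\frac1{\sqrt2},
\]
with strict inequality if $q<1/\sqrt2$.
\end{lemma}

\begin{proof}
The weak inequality follows from \eqref{tal}. Suppose that $V=1-q^2>1/2$. Fix $\rho>0$ with $V-2\rho>\sqrt{V/2}$, and take $\beta$ from \eqref{pure}. Let $\eps>0$ be small and $t=\eps n$. Put $U=tX_0+\sqrt t\,G_1$, where $X_0\sim\mu_n$ and $G_1\sim\gamma_n$ are independent. The conditional law $\mu^U$ of $X_0$ given $U$ is proportional to $e^{U\cdot x}\mu_n(dx)$. Let $b(U)$ be its barycenter. The mutual information of $X_0$ and $U$ satisfies
\[
J:=\E\KL(\mu^U\|\mu_n)\le\frac t2\,\E|X_0-z_n|^2=\frac{\eps n}2\,(V+o(1)),
\]
as one sees by comparing the law of $U$ given $X_0$ with that of $tz_n+\sqrt t\,G_1$.

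For probability measures $\nu,\mu$ and a set $S$ one has $\nu(S)\log(1/\mu(S))\le\KL(\nu\|\mu)+1$. Apply this to $\mu^U$, $\mu_n$ and the set in \eqref{pure}, with $v$ in the direction of $b(U)-z_n$. We get
\[
\E|b(U)-z_n|\le\rho+\frac{2(J+1)}{\beta n}\le\rho+\frac\eps\beta+o(1).
\]

Given $(X_0,G_1)$, sample $(X,G_2)$ from the coupling \eqref{tal} of $\mu^U$ and $\gamma_n$. Then $X\sim\mu_n$, and $G_2\sim\gamma_n$ is independent of $G_1$. Since $\E\KL(\mu^U\|\sigma)=\KL(\mu_n\|\sigma)+J$, Jensen's inequality gives
\[
\frac{\E\,X\cdot G_2}{\sqrt n}\ge\frac{e^{-\eps V/2}}{\sqrt2}-o(1).
\]
The divergence of $b$ is the trace of the covariance of $\mu^U$, namely $1-|b|^2$. So Gaussian integration by parts gives
\[
\frac{\E\,X\cdot G_1}{\sqrt n}=\frac{\E\,b(U)\cdot G_1}{\sqrt n}=\sqrt\eps\,\big(1-\E|b(U)|^2\big)\ge\sqrt\eps\,\Big(V-2\rho-\frac{2\eps}\beta\Big)-o(1).
\]
Taking $G=G_1\cos\psi+G_2\sin\psi$ with the best $\psi$, we find
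\[
\omega^2\ge\eps\Big(V-2\rho-\frac{2\eps}\beta\Big)^2+\frac{e^{-\eps V}}2 .
\]
At $\eps=0$ the right side equals $1/2$ and has derivative $(V-2\rho)^2-V/2>0$.
\end{proof}

We come to the key step.

\begin{lemma}\label{lem:sign}
Let $E_n$ and $F_n$ be large and concentrated at $z_n$ and $z_n'$, where $z_n\cdot z_n'\ge0$. Suppose that $x\cdot y\ne0$ on $E_n\times F_n$. Let $(X,G)$ and $(X',G')$ be couplings of their normalized measures with $\gamma_n$, and let $\omega,\omega'>0$ be the corresponding limits in Lemma~\ref{lem:width}. Then
\[
\limsup_{n\to\infty}|z_n-z_n'|^2+(\omega+\omega')^2\le2 .
\]
\end{lemma}

\begin{proof}
For $\theta\in(-1,1)$ define a probability $\Prob_\theta$ as follows. The vectors $G,G'$ are jointly Gaussian with $\E\,G_iG'_j=\theta\delta_{ij}$. Given them, $X$ and $X'$ are sampled independently from the conditional laws of $X$ given $G$ and of $X'$ given $G'$. The density of $(G,G')$ with respect to $\gamma_n\otimes\gamma_n$ has $L^2$ norm $(1-\theta^2)^{-n/2}$. Hence every event $\mathcal S$ determined by $(X,X')$ satisfies
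\begin{equation}\label{mehler}
\Prob_\theta(\mathcal S)\le(1-\theta^2)^{-n/2}\,\Prob_0(\mathcal S)^{1/2}.
\end{equation}
By Lemma~\ref{lem:gap} and \eqref{mehler}, for every $\bar\theta\in(-1,0)$ there is $\eta>0$ such that
\begin{equation}\label{nogap}
\sup_{\bar\theta\le\theta\le0}\Prob_\theta\big(|X\cdot X'|\le\eta\big)\to0 .
\end{equation}

Write $X\cdot X'-z_n\cdot z_n'=(X-z_n)\cdot X'+z_n\cdot(X'-z_n')$. By \eqref{pure}, under $\Prob_0$ this difference exceeds any fixed $\rho>0$ in absolute value only with exponentially small probability. In view of \eqref{nogap}, it follows that $\liminf z_n\cdot z_n'>0$, and then that $\Prob_0(X\cdot X'\le0)$ is exponentially small. Define
\[
\theta_*=\inf\Big\{\bar\theta\in(-1,0]:\ \sup_{\bar\theta\le\theta\le0}\Prob_\theta(X\cdot X'\le0)\to0\Big\}.
\]
By \eqref{mehler} we have $\theta_*<0$. We claim that $\theta_*=-1$.

Suppose not. Take $\eta$ from \eqref{nogap} with $\bar\theta=\theta_*$. For $L\ge1$ consider
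\[
\Psi_n(\theta)=\E_\theta\,e^{-L\,X\cdot X'}=\sum_{j\ge0}\frac{(-L)^j}{j!}\sum_{k\ge0}\theta^k\,\langle\Pi_kf_j,\Pi_kf_j'\rangle .
\]
Here $f_j=\E[X^{\otimes j}\,|\,G]$ and $f_j'=\E[X'^{\otimes j}\,|\,G']$ are tensor-valued functions of norm at most $1$ in $L^2(\gamma_n)$, and $\Pi_k$ is the projection on the Hermite polynomials of degree $k$. Thus $\Psi_n$ extends holomorphically to the unit disc, where $|\Psi_n|\le e^L$.

Let $\eps>0$ be small. By \eqref{nogap} and the definition of $\theta_*$, for fixed $L$ and large $n$ we have $0\le\Psi_n\le2e^{-\eta L}$ on the segment $[\theta_*+\eps,0]$. Consider the disc with center $\theta_*+\eps$ and radius $\frac12\min\{|\theta_*|,1+\theta_*\}$, slit along this segment. At points within distance $2\eps$ of the center, the harmonic measure $\mathfrak h$ of the slit tends uniformly to $1$ as $\eps\to0$. Fix $\eps$, independently of $L$, so that $\eta\mathfrak h-(1-\mathfrak h)\ge\eta/2$ at these points. The two-constants theorem \cite[Section 4.3]{Ran} gives, for $\theta_*-\eps\le\theta<\theta_*+\eps$ and large $n$,
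\[
\Prob_\theta(X\cdot X'\le0)\le\Psi_n(\theta)\le(2e^{-\eta L})^{\mathfrak h}\,e^{L(1-\mathfrak h)}\le2e^{-\eta L/2}.
\]
Since $L$ is arbitrary, this contradicts the definition of $\theta_*$, and the claim is proved.

Therefore $\E_\theta|X-X'|^2\le2+o(1)$ for every fixed $\theta\in(-1,0)$. Project $X-X'$ on the constant vectors and on $G/\sqrt n$, which has mean zero and $L^2$ norm one. Since $\E_\theta\,X'\cdot G=\theta\,\E\,X'\cdot G'$, Bessel's inequality gives
\[
|z_n-z_n'|^2+(\omega+|\theta|\omega')^2\le\E_\theta|X-X'|^2+o(1)\le2+o(1).
\]
We conclude by letting $\theta\to-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
If the statement fails, there is a sequence of compact orthogonal-free sets $A_n$ such that $A_n\setminus D(e_n,\pi/4+\eps)$ is large for every choice of $e_n$. In particular $A_n$ is large. Lemma~\ref{lem:extract} gives large sets $E_n\subset A_n$ concentrated at $qe_n$. Lemma~\ref{lem:sign} with $F_n=E_n$ gives $\omega\le1/\sqrt2$, so $q=1/\sqrt2$ by Lemma~\ref{lem:width}.

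Apply the same argument to $A_n\setminus D(e_n,\pi/4+\eps)$. Along a subsequence, it contains large sets $F_n$ concentrated at $e_n'/\sqrt2$. Replacing $F_n$ by $-F_n$ if necessary, we may assume $e_n\cdot e_n'\ge0$. Lemmas~\ref{lem:width} and~\ref{lem:sign} now give $|e_n-e_n'|\to0$. Then $x\cdot e_n\to1/\sqrt2$ in probability on $F_n$, whereas $|x\cdot e_n|\le\cos(\pi/4+\eps)$ on $F_n$. This is a contradiction.
\end{proof}

\section{Proof of the stability estimate}\label{sec:proof}

We use the functional Blaschke--Santal\'o inequality of Artstein-Avidan, Klartag and Milman \cite{AKM}, in the form proved by Lehec.

\begin{theorem*}[\cite{Le}]
Let $f,g\ge0$ be Borel functions on $\R^N$ with $f(x)g(y)\le e^{-x\cdot y}$ for all $x,y$. If $f$ is integrable and has barycenter $0$, then $\int f\int g\le(2\pi)^N$.
\end{theorem*}

We need the following standard consequence, in which $B^N$ is the unit ball.

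\begin{lemma}\label{lem:santalo}
Let $L\subset\R^N$ be a bounded Borel set of positive volume, with barycenter $b$. If $y\cdot y'\ge-1$ for all $y,y'\in L$, then $|L|\le|B^N|\exp\big((N+2)|b|^2/2\big)$.
\end{lemma}

\begin{proof}
Let $f(x)=\int_0^\infty\one_{tL}(x)\,te^{-t^2/2}\,dt$. Then $f(x)\le e^{-t(x)^2/2}$, where $t(x)=\inf\{t>0:x\in tL\}$. Since $t(x)t(x')\ge-x\cdot x'$ when both are finite, we have $f(x)f(x')\le e^{x\cdot x'}$. Moreover $\int f=(2\pi)^{N/2}|L|/|B^N|$, and the barycenter $b_f$ of $f$ satisfies $|b_f|\le\sqrt{N+2}\,|b|$. Apply the theorem to $f(x+b_f)$ and $f(-y)e^{b_f\cdot y}$. By Jensen's inequality, the second function has integral at least $e^{-|b_f|^2}\int f$. Hence $(\int f)^2\le(2\pi)^Ne^{|b_f|^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
\renewcommand{\qedsymbol}{}
\end{proof}
\vspace{-2.2em}
\noindent It is enough to consider compact sets $A=-A$. Indeed, the result then extends to measurable symmetric sets by inner approximation. For a general $A$, the set $\tilde A=A\cup(-A)$ is orthogonal-free, $\delta(\tilde A)\le\delta(A)\le1$, and $\sigma(\tilde A\setminus A)\le d_n\delta(A)$. So \eqref{main} for $\tilde A$ implies \eqref{main} for $A$.

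We set $N=n-1$ and $m=n-2$, and assume that $n$ is large. All terms $o(1)$ are uniform in $A$. With $c_0$ as in Lemma~\ref{lem:sep}, we fix
\[
h=\frac{c_0}{10},\qquad I=(-hN,hN),\qquad\kappa=\frac23,\qquad\kappa'=\kappa\,\frac{N+1}N .
\]

\step{Step I: coordinates.}
Given a unit vector $e$, let $\Sigma$ be the unit sphere of $e^\perp$, a copy of $S^m$. We parametrize the open hemisphere around $e$, without its pole, by
\[
x=e\cos\alpha+u\sin\alpha,\qquad u\in\Sigma,\qquad s=N\log\tan\alpha\in\R .
\]
The cap of radius $\pi/4$ becomes $\{s<0\}$. Two points $(s,u)$ and $(s',u')$ are orthogonal if and only if
\begin{equation}\label{orth}
-u\cdot u'=e^{-(s+s')/N}.
\end{equation}
The measure $\sigma$ is proportional to $w(s)\,ds\,d\sigma(u)$, where
\[
w(s)=(\sqrt2\sin\alpha)^N\sqrt2\cos\alpha,\qquad w(0)=1,\qquad(\log w)'=\cos^2\alpha-\frac{\sin^2\alpha}N .
\]
We have $1/3\le(\log w)'\le1$ for $s\le0$, so $w_0=\int_{-\infty}^0w$ belongs to $[1,3]$. Also $(\log w)'\le0.55$ on $(-hN,\infty)$. Therefore $e^{\kappa s}-w(s)$ has the sign of $s$ on $I$, and
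\begin{equation}\label{weights}
|e^{\kappa s}-w(s)|\ge c\min\{|s|,1\}\,w(s),\qquad s\in I.
\end{equation}

Let $W\subset\R\times\Sigma$ correspond to $A$, and let $W_s\subset\Sigma$ be its slices, which are compact. Put $\chi=\one_W-\one_{\{s<0\}}$. This function has the sign of $s$ wherever it is not zero. Double integrals are taken with respect to $ds\,d\sigma(u)$. Define
\[
\Delta=-\iint\chi\,w=w_0\,\delta(A),\qquad\Lambda=\iint|\chi|\min\{|s|,1\}\,w .
\]
We shall prove that, for a suitable $e$,
\begin{equation}\label{goal}
\Lambda\le C\Delta .
\end{equation}
This implies the theorem. First, it gives $\Delta\ge0$. Second, for $0<\rho\le1$,
\[
\frac{\sigma(A\,\triangle\,D(e))}{d_n}\le\iint|\chi|\,w\le4\rho+\frac\Lambda\rho,
\]
and we obtain \eqref{main} by optimizing in $\rho$.

\step{Step II: choice of the axis.}
Let $k(s)=\one_I(s)\,e^{\kappa's}\sin\alpha\cos\alpha/w(s)$, and let $K(s)=\int_s^\infty k\big/\int_\R k$. We choose $e$ to maximize
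\[
\Theta(e)=\int_AK(s_e(x))\,d\sigma(x),\qquad s_e(x)=N\log\tan\arccos|x\cdot e| .
\]
The integrand is a Lipschitz and piecewise $C^1$ function of $x\cdot e$, so we may differentiate under the integral. When $e$ rotates with velocity $v\in e^\perp$, the derivative of $s_e$ at the point $(s,u)$ is $-N\,u\cdot v/(\sin\alpha\cos\alpha)$. Since $\int_\Sigma u\,d\sigma=0$, the first order condition is
\begin{equation}\label{center}
\iint_{s\in I}\chi\,e^{\kappa's}\,u=0 .
\end{equation}

On $I$ we have $(\log k)'\ge1/10$, so $K\ge1-e^{-hN/20}$ on $(-\infty,hN/2]$. Proposition~\ref{prop:local} therefore provides an axis $e_0$ with $\Theta(e_0)\ge\sigma(A)-e^{-cn}(\sigma(A)+d_n)$. As $K\le1$, and $K=0$ on $[hN,\infty)$, the maximality of $e$ gives
\begin{equation}\label{far}
\iint_{s\ge hN}\chi\,w\le Ce^{-cn}\Big(1+\frac{\sigma(A)}{d_n}\Big).
\end{equation}

\step{Step III: proof of \eqref{goal} up to an exponentially small error.}
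Let $W^\flat$ be the Borel set with slices $(W_s)^\flat$ for $s\in I$, with full slices for $s\le-hN$, and with empty slices for $s\ge hN$. Put $\lambda=\exp(-e^{-m})$ and
\[
L=\{\lambda e^{\kappa s/N}u:(s,u)\in W^\flat\}\subset e^\perp .
\]
We claim that $y\cdot y'\ge-1$ on $L$. Take $(s,u),(s',u')\in W^\flat$ and let $\tau=(s+s')/N$. If $\tau<2e^{-m}$, the claim follows from the choice of $\lambda$. Otherwise $s,s'\in I$, and $T=1-e^{-\tau}$ lies in $[e^{-m},c_0]$. By \eqref{orth}, Lemma~\ref{lem:sep} applies to $W_s$ and $-W_{s'}$. Since $\tau\le1/5$, it gives
\[
-u\cdot u'<1-\tfrac34(1-e^{-\tau})\le e^{-\kappa\tau},
\]
which proves the claim.

The volume and the barycenter $b$ of $L$ are given by
\[
\frac{|L|}{|B^N|}=\kappa\lambda^N\iint_{W^\flat}e^{\kappa s},\qquad\frac{|L|}{|B^N|}\,b=\kappa\lambda^{N+1}\iint_{W^\flat}e^{\kappa's}\,u .
\]
Replacing $(W_s)^\flat$ by $W_s$ for $s\in I$ changes these integrals by at most $Ce^{-c_0m+hN}\le e^{-cn}$. If $\iint_{s\in I}\chi e^{\kappa s}>0$, then $|L|\ge|B^N|/2$, and \eqref{center} gives $|b|\le Ce^{-cn}$. So by Lemma~\ref{lem:santalo} we have, in any case,
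\[
\iint_{s\in I}\chi\,e^{\kappa s}\le Ce^{-cn}.
\]
On $I$ write $-\chi w=\chi(e^{\kappa s}-w)-\chi e^{\kappa s}$. For $s\le-hN$ we have $-\chi w=|\chi|w$. Using \eqref{weights} and \eqref{far}, we obtain
\[
\Delta\ge c\Lambda-Ce^{-cn}\Big(1+\frac{\sigma(A)}{d_n}\Big).
\]
Since $\Delta=w_0(1-\sigma(A)/d_n)$, this first shows that $\sigma(A)\le2d_n$, and then that $c\Lambda\le\Delta+Ce^{-cn}$. If $\Delta\ge e^{-cn}$, we have proved \eqref{goal}. From now on we may therefore assume that
\begin{equation}\label{tiny}
\Lambda\le Ce^{-cn}.
\end{equation}

\step{Step IV: the points outside a thin layer.}
Put $H=n^{-1/2}$. We prove that
\begin{equation}\label{outer}
\iint_{s\ge H}\chi\,w+\iint_{H\le s<hN}\chi\,e^{\kappa's}\le o(1)\Lambda .
\end{equation}
By the definition of $\Lambda$, there is $s'\in[-H/2,-H/4]$ with $\sigma(\Sigma\setminus W_{s'})\le Cn\Lambda$. By \eqref{tiny} this measure is exponentially small. Let $s\ge H$. By \eqref{orth}, the sets $W_s$ and $-W_{s'}$ avoid the distance
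\[
r=\arccos e^{-(s+s')/N}\in[c\,n^{-3/4},\pi/2].
\]
Lemma~\ref{lem:nbhd} gives
\begin{equation}\label{slice}
\sigma(W_s)\le Cn\Lambda\,\big(2^{-m}+e^{-cn^{1/4}}\cos^m(0.9\,r)\big).
\end{equation}
Let $z=1-e^{-2s/N}$. Then $\sin^2r\ge z-2/N$, and $\sin(0.9\,r)\ge0.9\sin r$. Hence
\[
\cos^m(0.9\,r)\le C(1-0.81z)^{N/2},\qquad\text{while}\qquad w(s)\le\sqrt2\,e^{-s/N}(1-z/2)^{-N/2}.
\]
It follows that $\sigma(W_s)w(s)\le Cne^{-cn^{1/4}}e^{-s/N}\Lambda$. If moreover $s<hN\le N/10$, then $z\ge1.8\,s/N$. In this case $(1-0.81z)^{N/2}\le e^{-0.72s}\le e^{-\kappa's}$ and $2^{-m}e^{\kappa's}\le e^{-cn}$, so \eqref{slice} gives $\sigma(W_s)e^{\kappa's}\le Cne^{-cn^{1/4}}\Lambda$. Integrating in $s$, we obtain \eqref{outer}.

\step{Step V: the thin layer.}
Consider
\[
W'=\big(W\cap\{|s|<H\}\big)\cup\{s\le-H\},\qquad\chi'=\one_{W'}-\one_{\{s<0\}}=\chi\,\one_{\{|s|<H\}}.
\]
Orthogonal points have $s+s'\ge0$ by \eqref{orth}, so $W'$ is orthogonal-free. Define
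\[
\varphi(u)=\int_\R\chi'(s,u)\,ds\in[-H,H],\qquad g=-\int_\Sigma\varphi\,d\sigma,\qquad\Lambda_0=\iint s\,\chi'\le C\Lambda .
\]
Our goal in this step is
\begin{equation}\label{gain}
g\ge(1-o(1))\Lambda_0-o(1)\Lambda .
\end{equation}

We first show that the fibers of $W'$ are close to half-lines. The points $(s,u)$ and $(-s,-u)$ are orthogonal, so at most one of them lies in $W'$. Let $V$ be the set of $(s,u)$ for which neither does. Then $\one_V(s,u)=-\chi'(s,u)-\chi'(-s,-u)$ almost everywhere, so $V$ has measure $2g$. In particular $g\ge0$.

Let $\beta>0$ and $u\cdot v=e^{-\beta/N}$. If $(s,u)\in W'$, then $(\beta-s,-v)\notin W'$ by \eqref{orth}, and so $(s-\beta,v)\in W'\cup V$. Using this twice, first from $u$ to $v$ and then from $v$ to $u$, we get
\[
\one_{W'}(s,u)\big(1-\one_{W'}(s-2\beta,u)\big)\le\one_V(s-\beta,v)+\one_V(s-2\beta,u).
\]
Average over all such $v$ and integrate in $(s,u)$. The integral of the left side is then at most $4g$. On the other hand, for fixed $u$, the set of pairs $s_1<s_2$ with $(s_1,u)\notin W'$ and $(s_2,u)\in W'$ lies in $(-H,H)^2$, and a direct computation shows that its area is $\int s\chi'\,ds-\varphi(u)^2/2$. Integrating over the difference $s_2-s_1=2\beta\in(0,2H)$, we conclude that
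\begin{equation}\label{stripes}
0\le\Lambda_0-\frac12\int_\Sigma\varphi^2\,d\sigma\le8Hg .
\end{equation}

Next, let $-u\cdot u'=e^{-\beta/N}$ with $\beta\ge0$. The points $(s,u)$ and $(\beta-s,u')$ are never both in $W'$, so
\[
\chi'(s,u)+\chi'(\beta-s,u')\le\one_{[0,\beta]}(s).
\]
Integrating in $s$ gives $\varphi(u)+\varphi(u')\le\beta$. This means that
\[
L'=\{\rho u:u\in\Sigma,\ 0\le\rho\le e^{\varphi(u)/N}\}
\]
satisfies $y\cdot y'\ge-1$ for all $y,y'\in L'$. Its volume and barycenter $b'$ are given by
\[
\frac{|L'|}{|B^N|}=\int_\Sigma e^\varphi\,d\sigma,\qquad\frac{|L'|}{|B^N|}\,b'=\frac Nn\int_\Sigma e^{n\varphi/N}u\,d\sigma .
\]
We have $e^{\kappa's}\le w(s)$ on $(-hN,0)$. So \eqref{center} and \eqref{outer} give
\[
\Big|\int_\Sigma\varphi\,u\,d\sigma\Big|\le\iint|\chi'|\,|e^{\kappa's}-1|+\iint_{s\in I,\ |s|\ge H}|\chi|\,e^{\kappa's}\le\frac{C\Lambda}H .
\]
Since $\int\varphi^2\le2\Lambda_0\le C\Lambda$ by \eqref{stripes}, it follows that $|b'|\le C\sqrt n\,\Lambda$. By \eqref{tiny}, $(N+2)|b'|^2\le o(1)\Lambda$. Lemma~\ref{lem:santalo} now yields
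\[
1-g+\frac{e^{-H}}2\int_\Sigma\varphi^2\,d\sigma\le\int_\Sigma e^\varphi\,d\sigma\le1+o(1)\Lambda .
\]
Together with \eqref{stripes}, this proves \eqref{gain}.

\step{Step VI: conclusion.}
Let $\Lambda_1=\iint_{s\le-H}|\chi|\,w$. For $|s|<H$ we have $w(s)=1+(1/2+o(1))s$. By \eqref{outer} and \eqref{gain},
\[
\Delta=g-\iint\chi'(w-1)+\Lambda_1-\iint_{s\ge H}\chi\,w\ \ge\ \Big(\frac12-o(1)\Big)\Lambda_0+\Lambda_1-o(1)\Lambda .
\]
Again by \eqref{outer}, $\Lambda\le(1+o(1))\Lambda_0+\Lambda_1+o(1)\Lambda$. Therefore $\Delta\ge(1/2-o(1))\Lambda$. This proves \eqref{goal}, and Theorem~\ref{thm:main}. \hfill$\square$

\section{Nearly optimal sets}\label{sec:examples}

\begin{example}[Optimality of the exponent in \eqref{main}]
Fix $n\ge4$ and an axis $e$, and use the coordinates of Step I. The function $Y(u)=u_1u_2u_3$ on $\Sigma$ is odd, $1$-Lipschitz, bounded by $1$, and orthogonal in $L^2$ to all linear functions. For small $\eps>0$ put $\psi=\eps Y-\eps^2/4$, and let $A_\eps$ be the union of $\{s<N\psi(u)\}$ and its opposite. If $u\cdot u'<0$, then
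\[
\psi(u)+\psi(u')\le\eps|u+u'|-\frac{\eps^2}2\le\frac{|u+u'|^2}2=1+u\cdot u'\le-\log(-u\cdot u').
\]
By \eqref{orth}, $A_\eps$ is orthogonal-free. Since $Y$ has mean zero, $\delta(A_\eps)=O(\eps^2)$; here and below the constants depend on $n$.

The closest double cap to $A_\eps$ is at $L^1$-distance $O(\eps)$, so its axis is within $O(\eps)$ of $\pm e$. Its boundary is therefore a graph $s/N=l(u)+O(\eps^2)$, with $l$ linear and of size $O(\eps)$. Finally,
\[
\int_\Sigma|\eps Y-l|\,d\sigma\ge\int_\Sigma(\eps Y-l)\,Y\,d\sigma=\eps\int_\Sigma Y^2\,d\sigma .
\]
Thus $\sigma(A_\eps\,\triangle\,D(e'))\ge c(n)\,\eps$ for every unit vector $e'$, and $1/2$ cannot be replaced by a larger exponent in \eqref{main}.
\end{example}

\end{document}
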